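\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\begin{document}

\title[Uniqueness of higher-degree vortices]{The sharp range of uniqueness and minimality of higher-degree Ginzburg--Landau vortices in a disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ginzburg--Landau equation in the unit disc with boundary datum $e^{id\theta}$, $d\geqslant 2$. We show that the radial vortex is the only solution, and hence the only minimizer of the energy, if and only if it is linearly stable. This settles in every degree $d\geqslant 2$ the counterparts of two problems posed by Brezis in degree one. We then describe the transition. Just past the stability threshold, the solutions are exactly the radial vortex and one circle of minimizers with dihedral symmetry. For $d\geqslant 8$ this remains true up to the second Dirichlet eigenvalue of the disc. Finally, in the whole unstable range, we prove that minimizers among $d$-fold symmetric maps have exactly $d$ zeros, all of them simple.
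\end{abstract}

\maketitle

\section{Introduction}

Vortices of multiple charge tend to split into vortices of unit charge. The effect is common to superfluids, type-II superconductors and thin nematic films, and confinement works against it. In a sample that is only a few coherence lengths wide, a multiple vortex can be the ground state. As the sample grows, splitting may then occur in two ways. The vortex may stay optimal until it loses linear stability. Alternatively, a distant configuration may overtake it earlier, which produces a jump and hysteresis. Linear analysis and local bifurcation theory cannot exclude the second scenario.

We decide between the two scenarios for the Ginzburg--Landau energy in a disc, in every degree. In degree two this energy is also the reduced Landau--de Gennes energy of a planar nematic with radial anchoring (see \cite{HMZ} for this model).

\subsection{The model}
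Let $D\subset\RR^2\simeq\CC$ be the unit disc, and write $z=re^{i\theta}$. For $a,b\in\CC$ we set $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\wedge b=\operatorname{Im}(\bar ab)$. Given an integer $d\geqslant 1$ and $\lambda=\varepsilon^{-2}>0$, consider
\begin{equation}\label{eq:energy}
\En_\lambda(u)=\int_D|\nabla u|^2+\frac{\lambda}{2}\int_D(1-|u|^2)^2,
\qquad u\in z^d+H^1_0(D,\CC).
\end{equation}
Minimizers exist by the direct method. The critical points, which we call \emph{solutions}, satisfy
\begin{equation}\label{eq:GL}
-\Delta u=\lambda(1-|u|^2)u\quad\text{in }D,
\qquad u=e^{id\theta}\quad\text{on }\partial D.
\end{equation}
They are smooth on $\overline D$ and real analytic in $D$, and they satisfy $|u|\leqslant 1$. The problem is invariant under the rotations
\[
(T_\alpha u)(z)=e^{-id\alpha}u(e^{i\alpha}z),\qquad\alpha\in\RR,
\]
and under the reflection $u(z)\mapsto\overline{u(\bar z)}$.

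The \emph{radial vortex} is the solution $U=U_\lambda=f_\lambda(r)e^{id\theta}$, where $f=f_\lambda$ is the unique positive solution of
\begin{equation}\label{eq:ODE}
-f''-\frac{f'}{r}+\frac{d^2}{r^2}f=\lambda(1-f^2)f\quad\text{in }(0,1)
\end{equation}
with $f(0)=0$ and $f(1)=1$. It is classical that $f'>0$ in $(0,1]$ and that $f(r)=cr^d(1+O(r^2))$ as $r\to0$, with $c>0$; see \cite{BBH,HH}. By uniqueness and elliptic estimates, $U_\lambda$ depends continuously on $\lambda$. One half of the second variation of $\En_\lambda$ at $u$ is
\begin{equation}\label{eq:hessian}
\Hs_u(v)=\int_D|\nabla v|^2-\lambda(1-|u|^2)|v|^2+2\lambda(u\cdot v)^2,
\qquad v\in H^1_0(D,\CC).
\end{equation}
We say that $U$ is \emph{stable} if $\Hs_U\geqslant 0$, and \emph{unstable} otherwise.

For $d=1$, Brezis asked whether $U$ is the only solution and whether it is a minimizer \cite[Open Problems 2.1 and 2.2]{Brezis}. The second question goes back to \cite{BBH}. In this degree $U$ is stable for every $\lambda$ \cite{LL,M95}, and both questions now have affirmative answers. Pacard and Rivi\`ere \cite{PR} treated large $\lambda$. Minimality for all $\lambda$ is due to Chen, Liu, Wei and Yang \cite{CLWY}, and was extended to all dimensions by Ignat and Nguyen \cite{IN}. Uniqueness for all $\lambda$ is due to Deng, Li, Liu and Ma (see the account in \cite{CLWY24}).

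For $d\geqslant 2$ the answers must depend on $\lambda$, because $U$ is unstable when $\lambda$ is large; see Mironescu \cite{M95} and also \cite{Lin}. Comte and Mironescu \cite{CM} constructed nonradial solutions bifurcating from $U$. On the other side, strict convexity gives uniqueness as long as $\lambda$ does not exceed the first Dirichlet eigenvalue of $D$. Ji and Sheng \cite{JS} showed that uniqueness for Ginzburg--Landau Dirichlet problems persists slightly beyond this value. To our knowledge, the exact range of uniqueness, or of minimality, was not known for any $d\geqslant 2$.

An equivalence between stability and minimality is known when the maps may take values in $\RR^3$ \cite{INSZ20}. There, stability in the additional direction gives $-\Delta-\lambda(1-f^2)\geqslant 0$, and this inequality controls the whole energy difference. For $\CC$-valued maps, the expansion
\[
\En_\lambda(U+v)-\En_\lambda(U)=\Hs_U(v)+2\lambda\int_D(U\cdot v)|v|^2+\frac\lambda2\int_D|v|^4
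\]
contains a cubic term of indefinite sign. It has to be controlled up to the value of $\lambda$ at which $\Hs_U$ degenerates.

\subsection{Contributions of the present work}
From now on $d\geqslant 2$. Let $j_{m,k}$ be the $k$-th positive zero of the Bessel function $J_m$. The four lowest distinct Dirichlet eigenvalues of $D$ are
\[
j_{0,1}^2=5.78\ldots,\qquad j_{1,1}^2=14.68\ldots,\qquad
j_{2,1}^2=26.37\ldots,\qquad j_{0,2}^2=30.47\ldots
\]
Our main result shows that a stable radial vortex never coexists with another solution, stable or not.

\begin{theorem}\label{thm:main}
For every $d\geqslant 2$ there is $\lambda_d\in(j_{0,1}^2,8)$ such that, for $\lambda>0$, the following are equivalent:
\begin{enumerate}[i)]
\item $U_\lambda$ is the only solution of \eqref{eq:GL};
\item $U_\lambda$ is a global minimizer of $\En_\lambda$;
\item $U_\lambda$ is stable;
\item $\lambda\leqslant\lambda_d$.
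\end{enumerate}
\end{theorem}

The next theorem lists all the solutions past the threshold. We call a map $u$ \emph{$d$-fold symmetric} if $u(e^{2\pi i/d}z)=u(z)$. We call it \emph{dihedral} if, in addition, $u(\bar z)=\overline{u(z)}$.

\begin{theorem}\label{thm:branch}
For every $d\geqslant 2$ there is $\Lambda_d\in(\lambda_d,j_{1,1}^2]$ with the following property. For $\lambda_d<\lambda\leqslant\Lambda_d$ there is a dihedral solution $u_\lambda\neq U_\lambda$ such that the set of all solutions of \eqref{eq:GL} is
\[
\{U_\lambda\}\cup\{T_\alpha u_\lambda:\alpha\in\RR\}.
\]
The maps $T_\alpha u_\lambda$ are the global minimizers of $\En_\lambda$, and $u_\lambda\to U_{\lambda_d}$ in $C^2(\overline D)$ as $\lambda\downarrow\lambda_d$. If $d\geqslant 8$, one can take $\Lambda_d=j_{1,1}^2$.
\end{theorem}

The transition is therefore continuous in every degree. Our last result shows that the vortex splits completely as soon as the threshold is crossed.

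\begin{theorem}\label{thm:zeros}
Let $d\geqslant 2$ and $\lambda>\lambda_d$, and let $u$ minimize $\En_\lambda$ among $d$-fold symmetric maps. Then there is $z_0\in D\setminus\{0\}$ such that the zeros of $u$ are exactly the points $e^{2\pi ik/d}z_0$, $0\leqslant k<d$. At each of them $\det\nabla u>0$. If $\lambda_d<\lambda\leqslant j_{1,1}^2$, this applies to every global minimizer.
\end{theorem}

Two questions are left open. For $2\leqslant d\leqslant 7$ our value of $\Lambda_d$ is not explicit. For $\lambda>j_{1,1}^2$ we do not prove that global minimizers are $d$-fold symmetric.

Theorem~\ref{thm:main} is proved by splitting a solution into its odd and even parts under the rotation by $\pi/d$. The instability of $U$ is carried by the even part. We use this part both as a test function in $\Hs_U$ and, cubed and weighted, as a multiplier in its own equation. As a result, we need to know neither $\lambda_d$ nor the kernel of $\Hs_U$. The weighted estimates rely on the Hardy decomposition, as used in \cite[Lemma A.1]{INSZ15} and \cite[Section 4]{DMS}. The proof of Theorem~\ref{thm:zeros} adapts Mironescu's division argument \cite{M96} and the nodal-set method of Bauman, Carlson and Phillips \cite{BCP}.

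\subsection{Outline}
Section~\ref{sec:prelim} contains two Hardy-type inequalities and locates the stability threshold. In Section~\ref{sec:unique} we establish the symmetry of solutions and prove Theorem~\ref{thm:main}. Theorems~\ref{thm:branch} and~\ref{thm:zeros} are proved in Sections~\ref{sec:branch} and~\ref{sec:zeros}.

\section{Hardy-type inequalities and the stability threshold}\label{sec:prelim}

Throughout the paper we write
\[
t\coloneqq1-r^2.
\]
If $\chi(r)=r^a\psi(t)$, a direct computation gives
\begin{equation}\label{eq:radial}
-\chi''-\frac{\chi'}{r}+\frac{a^2}{r^2}\chi
=r^a\bigl(4(a+1)\psi'(t)-4(1-t)\psi''(t)\bigr).
\end{equation}

\subsection{Two weighted inequalities}
We say that $v$ has \emph{frequency at least $m$} if its Fourier series in $\theta$ contains only modes $e^{ik\theta}$ with $|k|\geqslant m$.

\begin{lemma}[Hardy-type inequalities]\label{lem:hardy}
Let $v\in H^1_0(D,\CC)$. If $v$ has frequency at least $2$, then
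\begin{equation}\label{eq:hardy2}
\int_D|\nabla v|^2\geqslant\int_D(8+36t^2)|v|^2.
\end{equation}
If $v$ has frequency at least $8$, then
\begin{equation}\label{eq:hardy8}
\int_D|\nabla v|^2\geqslant\int_D\Bigl(48+\frac{20}{t}\Bigr)|v|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ have frequency at least $m$. The space $C_c^\infty(D\setminus\{0\})$ is dense in $H^1_0$ and is preserved when finitely many Fourier modes are removed. By Fatou's lemma we may therefore assume that $v$ belongs to it. Given a smooth positive function $\chi$ on $(0,1)$, set $V=(-\chi''-\chi'/r+m^2\chi/r^2)/\chi$. Integration by parts yields
\[
\int_D|\nabla v|^2\geqslant\int_D|\partial_rv|^2+\frac{m^2}{r^2}|v|^2
=\int_D\chi^2\Bigl|\partial_r\Bigl(\frac v\chi\Bigr)\Bigr|^2+\int_DV|v|^2.
\]
For $m=2$ take $\chi=r^2\psi(t)$ with $\psi=te^{t+t^2}$. Then
\[
\psi'=(1+t+2t^2)e^{t+t^2},\qquad\psi''=(2+7t+4t^2+4t^3)e^{t+t^2}.
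\]
By \eqref{eq:radial}, $tV=4-8t+36t^2+16t^4$. Hence
\[
t\,(V-8-36t^2)=4\bigl[(1-2t)^2+t^2(1-t)(5-4t)\bigr]\geqslant0.
\]
For $m=8$ take $\chi=r^4t$, which gives $V=48/r^2+20/t$.
\end{proof}

\subsection{The stability threshold}
We shall use a standard comparison principle.

\begin{lemma}\label{lem:comp}
Let $g,F\in C^2([0,1])$ be positive in $(0,1]$. Suppose that $g$ is a solution and $F$ is a supersolution of \eqref{eq:ODE}, and that $g(1)\leqslant F(1)$. Then $g\leqslant F$.
\end{lemma}

\begin{proof}
The function $W=r(g'F-gF')$ satisfies $W'\geqslant\lambda r\,gF(g^2-F^2)$. Suppose that $(r_1,r_2)$ is a component of $\{r\in(0,1):g>F\}$. Then $W(r_1)\geqslant0$, so $W>0$ on $(r_1,r_2)$. Thus $g/F$ increases on this interval, which contradicts $g(r_2)\leqslant F(r_2)$.
\end{proof}

The stability threshold was studied in \cite{M95}. We need an explicit upper bound for it, and we give a complete argument.

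\begin{proposition}\label{prop:threshold}
There is $\lambda_d\in(j_{0,1}^2,8)$ such that $U_\lambda$ is stable if and only if $\lambda\leqslant\lambda_d$. For every $\lambda\geqslant 8$, the form $\Hs_{U_\lambda}$ is negative on some function that depends only on $r$.
\end{proposition}

\begin{proof}
\step{Step 1. Instability persists as $\lambda$ increases.}
Let $\kappa\geqslant1$. The function $f_{\kappa^2\lambda}(r/\kappa)$ solves \eqref{eq:ODE} with parameter $\lambda$. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:mono}
f_{\kappa^2\lambda}(r/\kappa)\leqslant f_\lambda(r)\qquad\text{for }r\in[0,1].
\end{equation}
Extend $v\in H^1_0(D,\CC)$ by zero and set $v_\kappa(z)=v(\kappa z)$. A change of variables gives
\begin{equation}\label{eq:scaling}
\Hs_{U_{\kappa^2\lambda}}(v_\kappa)
=\int_D|\nabla v|^2-\lambda|v|^2
+\lambda f_{\kappa^2\lambda}(r/\kappa)^2\bigl(|v|^2+2(e^{id\theta}\cdot v)^2\bigr)
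\leqslant\Hs_{U_\lambda}(v).
\end{equation}

\step{Step 2. Instability at $\lambda=8$.}
Let $F=r^2\psi(t)$ with $\psi=1+\frac t3+\frac{t^2}2$. By \eqref{eq:radial} and $d\geqslant2$,
\[
-F''-\frac{F'}r+\frac{d^2}{r^2}F\geqslant16\,r^2t.
\]
Since $F\geqslant r^2$, we have $1-F^2\leqslant t(2-t)$. Moreover,
\[
(2-t)\psi=2-\frac t6(2-4t+3t^2)\leqslant2.
\]
Hence $8(1-F^2)F\leqslant16\,r^2t$, and Lemma~\ref{lem:comp} gives $f_8\leqslant F$.

We test with the real function $v=t+2t^2$. Averaging in $\theta$, we find
\[
\Hs_{U_8}(v)\leqslant\int_D|\nabla v|^2-8v^2+16F^2v^2.
\]
Here $\int_D|\nabla v|^2=\frac{38}{3}\pi$ and $\int_Dv^2=\frac{32}{15}\pi$, while
\begin{align*}
\frac1\pi\int_DF^2v^2
&=\int_0^1(1-t)^2\Bigl(t+\frac73t^2+\frac76t^3+t^4\Bigr)^2\dd t\\
&=\frac1{30}+\frac7{90}+\frac2{27}+\frac{67}{1512}+\frac{31}{1296}+\frac7{1080}+\frac1{495}<0.27.
\end{align*}
Therefore $\Hs_{U_8}(v)<\pi(-4.4+4.32)<0$. Together with \eqref{eq:scaling}, this proves the last assertion.

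\step{Step 3. Conclusion.}
The set of $\lambda$ for which $U_\lambda$ is unstable is open. By Steps 1 and 2 it is a half-line $(\lambda_d,\infty)$ with $\lambda_d<8$. For $\lambda=j_{0,1}^2$ we have $\Hs_U(v)\geqslant\lambda\int_Df^2|v|^2>0$ for all $v\neq0$. The lowest eigenvalue of $\Hs_U$ is then positive, and it stays positive for nearby $\lambda$. Hence $\lambda_d>j_{0,1}^2$.
\end{proof}

\section{Uniqueness in the stable range: Proof of \texorpdfstring{Theorem~\ref{thm:main}}{Theorem 1}}\label{sec:unique}

\subsection{Symmetry of solutions}
Let $\varphi>0$ be the first Dirichlet eigenfunction of $D$, normalized in $L^2$, and put
\[
\sigma(u)=\int_Du\,\varphi\in\CC.
\]
We shall use the identity
\begin{equation}\label{eq:cubic}
(|a|^2a-|b|^2b)\cdot(a-b)=\tfrac12(|a|^2+|b|^2)|a-b|^2+\tfrac12(|a|^2-|b|^2)^2,
\end{equation}
whose right-hand side is positive unless $a=b$.

\begin{lemma}\label{lem:sym}
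Let $\lambda\leqslant j_{1,1}^2$. Two solutions with the same value of $\sigma$ coincide. Consequently, every solution is $d$-fold symmetric, every solution with $\sigma(u)\in\RR$ is dihedral, and $U$ is the only solution with $\sigma(u)=0$.
\end{lemma}

\begin{proof}
Let $u_1,u_2$ be solutions such that $w=u_1-u_2$ satisfies $\sigma(w)=0$. Then $\int_D|\nabla w|^2\geqslant j_{1,1}^2\int_D|w|^2$. Subtracting the two equations and testing with $w$, we get
\[
\int_D|\nabla w|^2-\lambda|w|^2+\lambda(|u_1|^2u_1-|u_2|^2u_2)\cdot w=0.
\]
By \eqref{eq:cubic}, $w=0$. For the consequences, compare $u$ with the solutions $u(e^{2\pi i/d}z)$, $\overline{u(\bar z)}$ and $U$. Their values of $\sigma$ are $\sigma(u)$, $\overline{\sigma(u)}$ and $0$.
\end{proof}

\subsection{The odd and even parts}
On $d$-fold symmetric maps, the operation $u^\sharp(z)=u(e^{i\pi/d}z)$ is an involution. For a $d$-fold symmetric solution $u$ we write
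\[
u=p+q,\qquad p=\tfrac12(u-u^\sharp),\qquad q=\tfrac12(u+u^\sharp).
\]
Then $p^\sharp=-p$, $q^\sharp=q$ and $|q|\leqslant1$. On $\partial D$ we have $p=e^{id\theta}$ and $q=0$. Any map $v$ with $v^\sharp=-v$ has frequency at least $d$. Both $u=q+p$ and $u^\sharp=q-p$ satisfy the differential equation in \eqref{eq:GL}. Adding and subtracting, we obtain
\begin{align}
-\Delta q&=\lambda(1-|p|^2-|q|^2)q-2\lambda(p\cdot q)p,\label{eq:q}\\
-\Delta p&=\lambda(1-|p|^2)p-\lambda Z,\qquad\text{where }Z\coloneqq|q|^2p+2(p\cdot q)q.\label{eq:p}
\end{align}
Thus $p$ solves the same problem as $U$, up to the forcing term $Z$. The next lemma bounds $Z$ in terms of $q$ alone.

\begin{lemma}\label{lem:q}
Let $\lambda\leqslant8$ and let $u=p+q$ be a solution. Then
\begin{equation}\label{eq:qbounds}
|q|^2\leqslant\frac{16}{27}\,t^2\quad\text{in }D,
\qquad\qquad
\int_D\frac{|Z|^2}{t^2}\leqslant\frac{16}{9}\int_D|q|^4.
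\end{equation}
\end{lemma}

\begin{proof}
On the open set $\{q\neq0\}$, equation \eqref{eq:q} gives
\[
-\Delta|q|\leqslant\lambda(1-|q|^2)|q|\leqslant\frac{16}{3\sqrt3}
=-\Delta\Bigl(\frac{4t}{3\sqrt3}\Bigr).
\]
Since $q$ vanishes on the boundary of this set, the first bound follows from the maximum principle.

For the second bound write $q=ty$, where $y$ is smooth on $\overline D$. Then
\[
-t\Delta q=-\operatorname{div}(t^2\nabla y)+4ty.
\]
We take the scalar product with $|y|^2y$ and integrate. Since $\nabla y:\nabla(|y|^2y)\geqslant0$, equation \eqref{eq:q} yields
\[
4\int_D\frac{|q|^4}{t^3}\leqslant\int_D\frac{|q|^2\,q\cdot(-\Delta q)}{t^2}
\leqslant\lambda\int_D\frac{|q|^4-P}{t^2},
\qquad P\coloneqq|p|^2|q|^4+2(p\cdot q)^2|q|^2.
\]
The function $t^{-2}-\frac12t^{-3}$ attains its maximum $\frac{16}{27}$ at $t=\frac34$. As $\lambda\leqslant8$, we deduce
\[
\int_D\frac P{t^2}\leqslant\int_D\Bigl(\frac1{t^2}-\frac1{2t^3}\Bigr)|q|^4
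\leqslant\frac{16}{27}\int_D|q|^4.
\]
Finally, $|Z|^2=|p|^2|q|^4+8(p\cdot q)^2|q|^2\leqslant3P$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since minimizers exist, i) implies ii). Clearly ii) implies iii). Proposition~\ref{prop:threshold} shows that iii) and iv) are equivalent. It remains to prove i) when $U$ is stable. In that case $\lambda<8$.

Let $u$ be a solution. By Lemma~\ref{lem:sym} it is $d$-fold symmetric, so we may write $u=p+q$ as above. Set $w=p-U\in H^1_0(D,\CC)$ and
\[
a=\Bigl(\int_Dt^2|w|^2\Bigr)^{1/2},\qquad
b=\Bigl(\int_D\frac{|Z|^2}{t^2}\Bigr)^{1/2},\qquad
N=\int_D|q|^4.
\]

\step{Step 1. The odd part.}
We subtract the equation for $U$ from \eqref{eq:p} and test with $w$. By \eqref{eq:cubic},
\[
\int_D|\nabla w|^2-\lambda|w|^2\leqslant-\lambda\int_Dw\cdot Z\leqslant8ab.
\]
Since $w^\sharp=-w$, the map $w$ has frequency at least $2$. By \eqref{eq:hardy2}, the left-hand side is at least $36a^2$. Therefore
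\begin{equation}\label{eq:ab}
a\leqslant\tfrac29\,b.
\end{equation}

\step{Step 2. The even part.}
Testing \eqref{eq:q} with $q$ gives
\[
\int_D|\nabla q|^2=\lambda\int_D(1-|p|^2-|q|^2)|q|^2-2(p\cdot q)^2.
\]
We insert this into the stability inequality $\Hs_U(q)\geqslant0$ and use $U=p-w$:
\begin{align*}
N&\leqslant\int_D(|U|^2-|p|^2)|q|^2+2(U\cdot q)^2-2(p\cdot q)^2\\
&=\int_D-2\,w\cdot Z+|w|^2|q|^2+2(w\cdot q)^2.
\end{align*}
The last two terms add up to at most $3|w|^2|q|^2$. The first bound in \eqref{eq:qbounds} then gives
\begin{equation}\label{eq:N}
N\leqslant2ab+\tfrac{16}9a^2.
\end{equation}

\step{Step 3. Conclusion.}
Combining \eqref{eq:ab}, \eqref{eq:N} and the second bound in \eqref{eq:qbounds}, we find
\[
N\leqslant\Bigl(\frac49+\frac{64}{729}\Bigr)b^2
\leqslant\frac{388}{729}\cdot\frac{16}{9}\,N=\frac{6208}{6561}\,N.
\]
Hence $N=0$, that is, $q=0$. Then $b=0$, and \eqref{eq:ab} gives $w=0$. Thus $u=U$.
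\end{proof}

\section{Solutions past the threshold: Proof of \texorpdfstring{Theorem~\ref{thm:branch}}{Theorem 2}}\label{sec:branch}

\subsection{Reduction to one variable}
We perform a global Lyapunov--Schmidt reduction. Let $\Xs$ be the real Hilbert space of dihedral maps in $H^1_0(D,\CC)$. The functional $\sigma$ is real on $\Xs$, so
\[
\Xs=\RR\varphi\oplus\Xs_0,\qquad\Xs_0=\{v\in\Xs:\sigma(v)=0\}.
\]
Only multiples of $d$ occur as Fourier modes of elements of $\Xs$. Hence $\int_D|\nabla v|^2\geqslant j_{2,1}^2\int_D|v|^2$ on $\Xs_0$. For $\lambda<j_{2,1}^2$, it follows that $\Hs_u$ is coercive on $\Xs_0$, uniformly in $u$. For each $s\in\RR$, the energy $\En_\lambda$ therefore has exactly one critical point $u_{\lambda,s}$ on the affine space $z^d+s\varphi+\Xs_0$, namely its minimizer. The energy is a continuous polynomial in $(\lambda,u)$. By the implicit function theorem, $u_{\lambda,s}$ and
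\[
G_\lambda(s)\coloneqq\En_\lambda(u_{\lambda,s})
\]
are real analytic in $(\lambda,s)$.

A critical point in the class of dihedral maps solves \eqref{eq:GL}, as one sees by averaging test functions over the finite symmetry group. So $u_{\lambda,s}$ is a solution if and only if $G_\lambda'(s)=0$. We have $u_{\lambda,0}=U_\lambda$ and $G_\lambda'(0)=0$. Differentiating twice gives
\begin{equation}\label{eq:G2}
G_\lambda''(s)=2\min_{\zeta\in\Xs_0}\Hs_{u_{\lambda,s}}(\varphi+\zeta).
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $\lambda\leqslant j_{1,1}^2$. The solutions other than $U_\lambda$ are exactly the maps $T_\alpha u_{\lambda,s}$ with $\alpha\in\RR$, $s>0$ and $G_\lambda'(s)=0$. At least one such $s$ exists when $\lambda>\lambda_d$, and none exists when $\lambda\leqslant\lambda_d$.
\end{lemma}

\begin{proof}
We have $\sigma(T_\alpha u)=e^{-id\alpha}\sigma(u)$. By Lemma~\ref{lem:sym}, a solution $u\neq U_\lambda$ can be rotated so that $s=\sigma(u)>0$. It is then dihedral, and so it equals $u_{\lambda,s}$. The last assertion is Theorem~\ref{thm:main}.
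\end{proof}

\subsection{Stability of nonradial solutions}

\begin{proposition}\label{prop:stable}
Let $d\geqslant8$ and $\lambda\leqslant j_{1,1}^2$. If $u\neq U$ is a dihedral solution, then $\Hs_u(v)>0$ for every $v\in\Xs\setminus\{0\}$.
\end{proposition}

\begin{proof}
Write $u=p+q$ as in Section~\ref{sec:unique}, and note that $\lambda<15$.

\step{Step 1. A pointwise bound for $p$.}
The map $h=p-z^d$ vanishes on $\partial D$. Since $|\Delta u|\leqslant2\lambda/(3\sqrt3)<5.8$, we also have $|\Delta h|<5.8$. The relations $h(\bar z)=\overline{h(z)}$ and $h^\sharp=-h$ show that $\operatorname{Im}h=0$ on the rays $\theta\in\frac\pi d\ZZ$, and that $\operatorname{Re}h=0$ on the rays $\theta\in\frac\pi{2d}+\frac\pi d\ZZ$. On a sector $|\theta-\theta_0|\leqslant\frac\pi{2d}$, the function
\[
B=\frac{r^2}4\Bigl(\frac{\cos2(\theta-\theta_0)}{\cos(\pi/d)}-1\Bigr)
\]
satisfies $-\Delta B=1$ and $0\leqslant B\leqslant\frac14(\sec\frac\pi8-1)<0.0207$. We compare each component of $h$ with $\pm5.8B$ on the corresponding sectors. This gives $|h|\leqslant\sqrt2\cdot5.8\cdot0.0207<0.17$. Hence
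\[
|p|^2\leqslant(r^8+0.17)^2\leqslant\tfrac75r^{16}+\tfrac72(0.17)^2.
\]
Since $441\,t\,r^{16}\leqslant441\cdot8^8/9^9<20$, we conclude that
\begin{equation}\label{eq:pbound}
\lambda(1+21|p|^2)\leqslant47+441\,r^{16}\leqslant47+\frac{20}t.
\end{equation}

\step{Step 2. Splitting the second variation.}
Write $v=\xi+\eta$ with $\xi,\eta\in\Xs$, $\xi^\sharp=-\xi$ and $\eta^\sharp=\eta$. Terms that are odd under $\sharp$ integrate to zero. Therefore
\begin{equation}\label{eq:split}
\begin{aligned}
\Hs_u(v)={}&\mathcal A(\eta)+\int_D|\nabla\xi|^2-\lambda(1-|p|^2-|q|^2)|\xi|^2\\
&+2\lambda\int_D\bigl[(q\cdot\eta)^2+(p\cdot\xi)^2+(q\cdot\xi)^2\bigr]+4\lambda\int_D\xi\cdot Y,
\end{aligned}
\end{equation}
where
\begin{align*}
\mathcal A(\eta)&=\int_D|\nabla\eta|^2-\lambda(1-|p|^2-|q|^2)|\eta|^2+2\lambda(p\cdot\eta)^2,\\
Y&=(q\cdot\eta)p+(p\cdot\eta)q+(p\cdot q)\eta=2(q\cdot\eta)p+\bar p\,q\,\eta.
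\end{align*}
By Lemma~\ref{lem:sym}, $\sigma(q)=\sigma(u)\neq0$. So we can write $\eta=cq+\eta_0$ with $c\in\RR$ and $\eta_0\in\Xs_0$. The Fourier modes of $\eta_0$ are multiples of $2d$, and hence $\int_D|\nabla\eta_0|^2\geqslant j_{0,2}^2\int_D|\eta_0|^2$. Equation \eqref{eq:q} says that $q$ lies in the kernel of $\mathcal A$. It follows that
\[
\mathcal A(\eta)=\mathcal A(\eta_0)\geqslant(30-\lambda)\int_D|\eta_0|^2.
\]
Next, $|q\eta|\leqslant|q\cdot\eta|+|q\wedge\eta|$ and $|q\wedge\eta|=|q\wedge\eta_0|\leqslant|\eta_0|$. Thus
\[
4|\xi\cdot Y|\leqslant4|p||\xi|\bigl(3|q\cdot\eta|+|\eta_0|\bigr)
\leqslant2(q\cdot\eta)^2+|\eta_0|^2+22|p|^2|\xi|^2.
\]
We insert these bounds into \eqref{eq:split}, and then use \eqref{eq:hardy8} and \eqref{eq:pbound}:
\begin{align*}
\Hs_u(v)&\geqslant(30-2\lambda)\int_D|\eta_0|^2+\int_D|\nabla\xi|^2-\lambda(1+21|p|^2)|\xi|^2\\
&\geqslant(30-2\lambda)\int_D|\eta_0|^2+\int_D|\xi|^2.
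\end{align*}
This is positive unless $v=cq$. In that case \eqref{eq:split} gives $\Hs_u(v)=2\lambda c^2\int_D|q|^4>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
By elliptic estimates, any sequence of solutions with $\lambda\to\lambda_d$ has a subsequence converging in $C^2(\overline D)$. The limit is a solution for $\lambda=\lambda_d$, so it equals $U_{\lambda_d}$ by Theorem~\ref{thm:main}. This proves the convergence statement. It also shows that the positive critical points of $G_\lambda$ tend to $0$ uniformly as $\lambda\downarrow\lambda_d$.

For $\lambda>\lambda_d$ the radial vortex is not a minimizer. In view of Lemma~\ref{lem:reduction}, it only remains to show that $G_\lambda$ has at most one positive critical point in the stated range.

\step{Step 1. The case $d\geqslant8$.}
Let $\lambda\leqslant j_{1,1}^2$. By \eqref{eq:G2} and Proposition~\ref{prop:stable}, every positive critical point of $G_\lambda$ is a strict local minimum. Two of them would be separated by a local maximum, so there is at most one.

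\step{Step 2. Transversality at the threshold.}
Now let $d\geqslant2$ be arbitrary. The function $\Gamma(\lambda,s)=G_\lambda'(s)/s$ is analytic, and $\Gamma(\lambda,0)=G_\lambda''(0)$. Its zeros accumulate at $(\lambda_d,0)$, so $\Gamma(\lambda_d,0)=0$. We claim that
\begin{equation}\label{eq:transv}
\partial_\lambda\Gamma(\lambda_d,0)<0.
\end{equation}
By \eqref{eq:G2} there is $v\in\Xs$ with $\sigma(v)=1$ and $\Hs_{U_{\lambda_d}}(v)=0$. Since $U_{\lambda_d}$ is stable, $v$ solves the linearized equation. Hence $v$ is analytic in $D$ and vanishes on no open set. By elliptic regularity, $U_\lambda=u_{\lambda,0}$ depends smoothly on $\lambda$ in $C^1(\overline D)$. The function
\[
\omega(r)=\frac{\partial}{\partial\kappa}\Big|_{\kappa=1}f_{\kappa^2\lambda_d}(r/\kappa)
\]
is therefore continuous on $[0,1]$. It is nonpositive by \eqref{eq:mono}, and $\omega(1)=-f_{\lambda_d}'(1)<0$. Differentiating the identity in \eqref{eq:scaling}, we find $c>0$ such that
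\[
\Hs_{U_{\kappa^2\lambda_d}}(v_\kappa)\leqslant-c(\kappa-1)
\]
for $\kappa>1$ close to $1$. By \eqref{eq:G2}, the left-hand side is at least $\frac12\sigma(v_\kappa)^2\,\Gamma(\kappa^2\lambda_d,0)$. Since $\sigma(v_\kappa)\to1$, this proves \eqref{eq:transv}.

\step{Step 3. Conclusion.}
By \eqref{eq:transv}, the zeros of $\Gamma$ near $(\lambda_d,0)$ form an analytic graph $\lambda=\ell(s)$ with $\ell(0)=\lambda_d$. Lemma~\ref{lem:reduction} gives $\ell(s)>\lambda_d$ for small $s>0$. Being analytic, $\ell$ is then strictly increasing on some interval $[0,s_0]$. For $\lambda$ close to $\lambda_d$, all positive critical points of $G_\lambda$ lie in $(0,s_0)$. Hence there is at most one.
\end{proof}

\section{Splitting of the vortex: Proof of \texorpdfstring{Theorem~\ref{thm:zeros}}{Theorem 3}}\label{sec:zeros}

The following lemma is the version for the disc of Mironescu's argument in \cite{M96}.

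\begin{lemma}\label{lem:centre}
Let $\lambda>0$. If $u$ is a $d$-fold symmetric solution and $u(0)=0$, then $u=U$.
\end{lemma}

\begin{proof}
Since $|\Delta u|\leqslant\lambda|u|$, the lowest-order term in the Taylor series of $u$ at $0$ is a harmonic polynomial. It is nonconstant and $d$-fold symmetric, so its degree is at least $d$. Thus $u=c_1z^d+c_2\bar z^d+O(r^{d+1})$ for some $c_1,c_2\in\CC$.

Set $w=u/f$ and $\tau=\log r$. As $\tau\to-\infty$, we have $w_\tau\to0$ uniformly, and $w(\tau,\cdot)$ converges in $C^1$ to a linear combination of $e^{id\theta}$ and $e^{-id\theta}$. By \eqref{eq:GL} and \eqref{eq:ODE},
\[
w_{\tau\tau}+\frac{2f_\tau}{f}w_\tau+w_{\theta\theta}+d^2w+\lambda r^2f^2(1-|w|^2)w=0.
\]
Consider
\[
M(\tau)=\int_0^{2\pi}\Bigl(|w_\tau|^2-|w_\theta|^2+d^2|w|^2-\frac\lambda2r^2f^2(1-|w|^2)^2\Bigr)\dd\theta.
\]
The equation for $w$ gives
\[
M'(\tau)=-\frac{4f_\tau}f\int_0^{2\pi}|w_\tau|^2\dd\theta
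-\frac\lambda2(r^2f^2)_\tau\int_0^{2\pi}(1-|w|^2)^2\dd\theta\leqslant0.
\]
We have $M(-\infty)=0$, while the boundary condition gives $M(0)=\int_0^{2\pi}|w_\tau|^2\dd\theta\geqslant0$. Hence $M$ is constant. Then $w_\tau\equiv0$, and so $w=e^{id\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
The last assertion follows from Lemma~\ref{lem:sym}. Let $u$ be a minimizer among $d$-fold symmetric maps. Averaging test functions shows that $u$ solves \eqref{eq:GL}. Moreover $u\neq U$. For $\lambda_d<\lambda\leqslant8$ this follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:sym}. For $\lambda\geqslant8$ it follows from the last assertion of Proposition~\ref{prop:threshold}. By Lemma~\ref{lem:centre}, $u(0)\neq0$.

For a unit vector $\nu\in\CC$ we set $P_\nu=\{z\in\overline D:u(z)\cdot\nu>0\}$.

\step{Step 1. Every component of $P_\nu$ meets $\partial D$.}
Let $O$ be the union of the components that do not. This set is open and invariant under the rotation by $2\pi/d$, and $u\cdot\nu=0$ on $\partial O$. The reflected map
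\[
\tilde u=u-2\,\mathbf 1_O\,(u\cdot\nu)\nu
\]
is $d$-fold symmetric and has the same boundary values and the same energy as $u$. It is therefore a minimizer in the same class, and so it is analytic in $D$. It agrees with $u$ on the nonempty open set $P_{-\nu}\cap D$. Hence $\tilde u=u$, which means that $O=\emptyset$.

\step{Step 2. If $z_1\in D\setminus\{0\}$ and $u(z_1)\cdot\nu=0$, then $\nabla(u\cdot\nu)(z_1)\neq0$.}
Define a continuous function $\beta$ on $\overline D$ by $\beta(z^d)=u(z)\cdot\nu$. On $\partial D$, it is positive on one open half-circle and negative on the opposite one. By Step 1, applied to $\nu$ and to $-\nu$, the sets $\{\beta>0\}$ and $\{\beta<0\}$ are path connected.

Suppose that the gradient vanishes at $z_1$. The lowest-order Taylor term of $u\cdot\nu$ at $z_1$ is then a harmonic polynomial of degree at least two. The map $z\mapsto z^d$ is conformal near $z_1$. Hence there are four short segments issuing from $z_1^d$ on which $\beta$ has alternating signs, in cyclic order. Joining the two positive segments inside $\{\beta>0\}$, we obtain a Jordan curve in $\{\beta>0\}\cup\{z_1^d\}$ that separates the two negative segments. This contradicts the connectedness of $\{\beta<0\}$.

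At a zero of $u$, Step 2 applies to every $\nu$. Hence $\det\nabla u\neq0$ at each zero, and the zeros are finite in number.

\step{Step 3. The Jacobian is positive at each zero.}
Since $u\wedge\Delta u=0$, there is $\Phi\in C^\infty(\overline D)$ with
\[
\nabla\Phi=(u\wedge\partial_2u,\;-u\wedge\partial_1u).
\]
The flow of this vector field has the following properties.
\begin{enumerate}[a)]
\item On $\partial D$ we have $\partial_r\Phi=u\wedge\partial_\theta u=d>0$.
\item Near a zero $z_1$ of $u$ we have $\nabla\Phi(z)=\det\nabla u(z_1)\,(z-z_1)+O(|z-z_1|^2)$. So $z_1$ is a source if the Jacobian is positive, and a sink if it is negative.
\item If $z\in D\setminus\{0\}$ and $u(z)\neq0$, then $\nabla\Phi(z)\neq0$. This is Step 2 with $\nu=iu(z)/|u(z)|$.
\item We have $\sum_k\partial_k\Phi\,(u\wedge\partial_ku)=0$. So $u/|u|$ is constant along each trajectory that does not start at a zero of $u$.
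\end{enumerate}
Choose $\nu$ with $u(0)\cdot\nu<0$, so that $0\notin\overline{P_\nu}$. By d), a trajectory that starts in $P_\nu$ remains there. The flow is a gradient flow with finitely many stationary points. By b) and c), such a trajectory either reaches $\partial D$ in finite time or converges to a sink. By a) and b), each alternative holds on a relatively open subset of $P_\nu$. Every component of $P_\nu$ meets $\partial D$, so the first alternative holds on all of $P_\nu$.

Suppose that a zero of $u$ were a sink. Since $u$ is a local diffeomorphism there, the basin of attraction of this zero would contain points of $P_\nu$. This is impossible. Hence $\det\nabla u>0$ at every zero.

\step{Step 4. Conclusion.}
The boundary datum has degree $d$, so $u$ has exactly $d$ zeros. They avoid the origin and are permuted by the rotation by $2\pi/d$. They therefore form a single orbit of this rotation.
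\end{proof}

\end{document}
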